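\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

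\begin{document}
\title[Automorphism groups and quotients of finite volume]
{Automorphism groups of domains and K\"ahler--Einstein manifolds
with quotients of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete K\"ahler--Einstein manifold of negative Ricci
curvature, for instance a bounded pseudoconvex domain in $\CC^n$. We
prove that if $M$ has a quotient of finite volume, then $M$ is the
product of a bounded symmetric domain and a manifold with discrete
automorphism group. Nothing is assumed about the topology or the
sectional curvature of $M$. This proves the finite-volume form of
Kazhdan's conjecture and extends the theorem of Nadel and Frankel to
noncompact quotients. We also treat bounded domains that are not
pseudoconvex. As an application, along domains with such quotients the
group $\Aut_0(D)$ itself, and not only its dimension, is upper
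semicontinuous in the Hausdorff metric.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

By a theorem of H.~Cartan, the biholomorphic self-maps of a bounded
domain $D\subset\CC^n$ form a Lie group $\Aut(D)$. In general its
identity component $\Aut_0(D)$ has no special structure: all compact
connected Lie groups occur \cite{BD,SZ}, and so do many noncompact ones
(see \cite{ST}). Continuous symmetry is nevertheless exceptional.
Fridman, Ma and Poletsky \cite{FMP} proved that $\dim\Aut(D)$ is upper
semicontinuous on the space $\HH^n$ of bounded domains, metrized by the
Hausdorff distance between boundaries. They also showed that the group
itself is not: domains with group $S^1$ may converge to a domain with
group $\RR$.

Much more is expected when $D$ has a large discrete group of
automorphisms. Kazhdan conjectured that an irreducible bounded domain
with a compact quotient is symmetric as soon as $\dim\Aut(D)>0$. Let us
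say that a connected complex manifold $M$ {\em splits} if
$$M\cong B\times Y,\qquad \Aut_0(M)=\Aut_0(B),$$
where $B$ is a bounded symmetric domain and $Y$ is a complex manifold
with discrete automorphism group. Either factor may be a point. The
conjecture was proved in the following form by Nadel \cite{Na}, who
showed that $\Aut_0$ is semisimple, and Frankel \cite{Fr}.

\begin{Theorem}\label{T:nf}
The universal cover of a compact complex manifold with ample canonical
bundle splits.
\end{Theorem}

Many natural quotients, such as moduli spaces of curves and complements
of divisors, have finite volume but are not compact. Whether the
conjecture holds for them has long been an open problem; see
\cite{Si,Fr} and the introduction of \cite{KLW}. Liu and Wu studied the
semisimplicity of $\Aut_0$ in an early version of \cite{KLW}. The
strongest result known to us is in the current version, by Kuai, Liu and
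Wu. It states that a bounded domain with a quotient of finite
K\"ahler--Einstein volume splits, provided that the domain is
contractible and has the uniform squeezing property. Their proof uses
contractibility in Smith theory and $L^2$-cohomology, and uniform
squeezing to obtain bounded geometry.

Here we solve the problem with no additional hypothesis.

\begin{Theorem}\label{T:ke}
Let $M$ be a connected complete K\"ahler--Einstein manifold of negative
Ricci curvature, and let $\Gamma$ be a discrete subgroup of $\Aut(M)$.
Suppose that $\Gamma\bs M$ has finite volume or, more generally,
subexponential volume growth. Then $M$ splits, and the splitting is
isometric.
\end{Theorem}

The group $\Gamma$ may have torsion and need not be finitely generated.
The theorem applies to every bounded pseudoconvex domain, since such a
domain has a complete K\"ahler--Einstein metric \cite{CY,MY}. For bounded
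domains a second argument covers other notions of finiteness and does not
require pseudoconvexity.

\begin{Theorem}\label{T:bd}
Let $D\subset\CC^n$ be a bounded domain and let $\Gamma$ be a discrete
subgroup of $\Aut(D)$. Then $D$ splits in each of the following cases:
\begin{enumerate}
\item[(a)] $\Gamma\bs D$ has finite volume in some complete
$\Aut(D)$-invariant K\"ahler metric;
\item[(b)] $\int_{\Gamma\bs D}K(z,z)\,dV<\infty$, where $K$ is the
Bergman kernel of $D$;
\item[(c)] $\Gamma$ acts freely and $\Gamma\bs D$ is a Zariski open
subset of a compact complex manifold.
\end{enumerate}
\end{Theorem}

In particular, we obtain the finite-volume form of Kazhdan's conjecture.

\begin{Corollary}\label{C:ka}
Let $D$ and $\Gamma$ be as in Theorem \ref{T:bd}, and suppose that $D$ is
not a product of two complex manifolds of positive dimension. Then either
$D$ is symmetric or $\Gamma$ has finite index in $\Aut(D)$.
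\end{Corollary}

The proofs concern the Lie algebra $\fg$ of complete holomorphic vector
fields. An abelian ideal of $\fg$ gives a holomorphic tensor field, the
exterior product of a basis. A semisimple ideal gives another, its
Casimir element. The group $\Gamma$ preserves these tensors up to
constant factors, and we show that they vanish. The vanishing of the
first means that $\fg$ is semisimple; the idea of excluding abelian
ideals by the negativity of the tangent bundle goes back to \cite{Na}.
The vanishing of the second forces the orbits to be complex submanifolds,
and the moment map then produces the splitting (Lemmas \ref{L:cas} and
\ref{L:sp}). Harmonic maps are not used, so we also get a short proof of
Theorem \ref{T:nf}.

On a noncompact quotient an invariant tensor need not vanish unless its
growth is controlled, and this is the main difficulty. The central
estimate of \cite{FMP}, their Lemma 2.4, bounds a complete vector field
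on a compact set by its norm on a ball. Its constant depends on Euclidean
distances to the boundary. In Theorem \ref{T:ha} we prove an intrinsic
estimate of this kind, whose constant depends only on the dimension and
which requires bounds only on the Ricci curvature. For Theorem \ref{T:bd}
we instead smooth the coordinate functions along the group.

In Section \ref{S:st} we show that the quotient is virtually a product,
and we return to $\HH^n$. For domains as in Theorem \ref{T:bd} the strong
form of semicontinuity, which fails in general, turns out to be true
(Theorem \ref{T:sc}).

\section{Basic facts}\label{S:bf}

Throughout, $M$ is either a bounded domain or a connected complete
K\"ahler--Einstein manifold normalized by $\Ric=-\omega$. In both cases
$\Aut(M)$ is a Lie group acting properly on $M$. It preserves a volume
form, written locally as $e^\varphi\,dV$, such that
$\omega=i\partial\bar\partial\varphi$ is a K\"ahler form. For a domain we
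take $e^\varphi=K(z,z)$. In the second case we take the Riemannian
volume; automorphisms are isometries because the complete
K\"ahler--Einstein metric is unique \cite{CY,MY}. In both cases
$-\omega/2\pi$ represents $c_1(TM)$. We identify real tangent vectors
with vectors of type $(1,0)$ and put
$\langle X,Y\rangle=\sum\varphi_{j\bar k}X^j\overline{Y^k}$.

Let $G=\Aut_0(M)$, and regard its Lie algebra $\fg$ as a space of
holomorphic vector fields. For a subalgebra $\fh\subset\fg$ we write
$$\fh_\CC=\fh\otimes\CC,\qquad \fh(z)=\{X(z):X\in\fh\},\qquad
\fh_z=\{X\in\fh:X(z)=0\}.$$
A tensor $s\in\fg_\CC^{\otimes m}$ defines a holomorphic section $\hat s$
of $TM^{\otimes m}$. If $\gamma\in\Aut(M)$ and
$\Ad(\gamma)s=\chi(\gamma)s$ with $\chi(\gamma)\in\CC^*$, then
\begin{equation}\label{e:inv}
(d\gamma_z)^{\otimes m}\hat s(z)=\chi(\gamma)\,\hat s(\gamma z).
\end{equation}

For $X\in\fg$ the function
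$\dv X=X\varphi+\sum\partial X^j/\partial z_j$ is globally defined. It is
purely imaginary because $X$ preserves the volume form. Write
$\dv X=2i\mu_X$. Since $\overline Y(\dv X)=\langle X,Y\rangle$ for every
tangent vector $Y$, we have
\begin{equation}\label{e:mm}
d\mu_X(Y)=\im\langle X,Y\rangle .
\end{equation}
Also $\mu_{\Ad(\gamma)X}\circ\gamma=\mu_X$ for $\gamma\in\Aut(M)$.
Differentiating this relation gives
\begin{equation}\label{e:br}
\im\langle X,Y\rangle=\pm\mu_{[X,Y]},\qquad X,Y\in\fg,
\end{equation}
where the sign depends only on the convention for the bracket.

We use two standard facts about semisimple groups \cite[Ch.~VI]{He}.
First, let $\fh$ be a semisimple ideal of $\fg$. Since isotropy groups
are compact, $\fh_z\subset\fk$ for some Cartan decomposition
$\fh=\fk+\fp$. In particular, the Killing form of $\fh$ is negative
definite on $\fh_z$. Second, in a connected semisimple group the
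normalizer of $\fk$ is the connected subgroup with Lie algebra $\fk$.

A discrete group $\Gamma\subset\Aut(M)$ acts freely off a null set.
Integrals over $\Gamma\bs M$ are integrals over a measurable fundamental
domain $\FF$. The divergence theorem holds for invariant locally
Lipschitz vector fields whose support is compact modulo $\Gamma$.

\begin{Lemma}\label{L:lat}
Suppose that $\nu(\FF)<\infty$ for an $\Aut(M)$-invariant measure $\nu$
with positive continuous density. Then $\Gamma$ is a lattice in $\Aut(M)$
and $\Gamma\cap G$ is a lattice in $G$.
\end{Lemma}

\begin{proof}
Take a continuous $\theta\ge0$ with compact support and
$\int\theta\,d\nu=1$. For every $g\in\Aut(M)$ we have
$\int_\FF\sum_\gamma\theta(g^{-1}\gamma z)\,d\nu(z)=1$. Integrate this
with respect to left Haar measure over a fundamental domain of $\Gamma$
in $\Aut(M)$. The measure of that domain comes out as $\int_\FF I\,d\nu$,
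where $I(z)=\int_{\Aut(M)}\theta(g^{-1}z)\,dg$. The function $I$ is
continuous and invariant, and it vanishes on the orbits that miss the
support of $\theta$. So $I$ is bounded, which proves the first claim. The
second follows because $G$ is open in $\Aut(M)$.
\end{proof}

\section{Proof of Theorem \ref{T:ke}}

The first three lemmas hold for both kinds of $M$ and do not involve
$\Gamma$. The first one refines the bound $\dim\fa\le n$ of \cite{FM}.

\begin{Lemma}\label{L:ab}
If $X_1,\dots,X_k$ is a basis of an abelian subalgebra $\fa\ne0$ of
$\fg$, then the holomorphic $k$-vector field $X_1\wedge\dots\wedge X_k$
is not identically zero.
\end{Lemma}

\begin{proof}
For $X,Y\in\fa$ the product $\langle X,Y\rangle$ is real by \eqref{e:br},
so $|X+iY|^2=|X|^2+|Y|^2$. Hence the kernel of the evaluation map
$\fa_\CC\to T_zM$ is $(\fa_z)_\CC$. On the open set where this map has
maximal rank, the kernel depends holomorphically on $z$. It is invariant
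under conjugation, so it is locally constant. Its elements therefore
vanish on an open set, and the kernel is zero.
\end{proof}

Let $\fh$ be a semisimple ideal of $\fg$ with Killing form $\beta$. Its
{\em Casimir tensor} is $\sum X_j\otimes X_j'$, where $\{X_j\}$ and
$\{X_j'\}$ are $\beta$-dual bases. This tensor is fixed by every
automorphism of $\fh$. Define a $G$-equivariant map $\xi:M\to\fh$ by
$$\beta(\xi(z),X)=\mu_X(z),\qquad X\in\fh .$$

\begin{Lemma}\label{L:cas}
Let $s$ be the Casimir tensor of $\fh$, and suppose that
$\hat s\equiv0$. Then for every $z\in M$:
\begin{enumerate}
\item $\fh(z)$ is a complex subspace of $T_zM$, and $\fh_z$ is the
centralizer of $\xi(z)$ in $\fh$;
\item the kernel of $d\xi_z$ is the orthogonal complement $N_z$ of
$\fh(z)$, and its dimension does not depend on $z$;
\item $\fh_z=\fk$ for a Cartan decomposition $\fh=\fk+\fp$, and $\fk$
contains a Cartan subalgebra of $\fh$.
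\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $\fq$ be the kernel of the evaluation map $\fh_\CC\to T_zM$, and
let $\perp$ refer to $\beta$. If $\eta\in\fq^\perp$, then the functional
$\beta(\eta,\cdot)$ comes from a covector at $z$. So $\hat s(z)=0$ means
that $\beta$ vanishes on $\fq^\perp\times\fq^\perp$, that is,
$\fq^\perp\subset\fq$. Thus $\fq^\perp\cap\bar\fq$ is contained in
$\fq\cap\bar\fq=(\fh_z)_\CC$ and is orthogonal to it. As $\beta$ is
definite on $\fh_z$, we get $\fq^\perp\cap\bar\fq=0$. Taking orthogonal
complements,
$$\fh_\CC=\fq+\bar\fq^{\perp}\subset\fq+\bar\fq .$$
For $Z,W\in\fq$ the element $Z+\overline W$ is congruent modulo $\fq$ to
$W+\overline W\in\fh$. Hence $\fh$ and $\fh_\CC$ have the same image in
$T_zM$, and this image is a complex subspace.

By \eqref{e:br}, a field $X\in\fh$ commutes with $\xi(z)$ if and only if
$\im\langle X(z),Y(z)\rangle=0$ for all $Y\in\fh$. Since we may choose
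$Y(z)=iX(z)$, this is equivalent to $X(z)=0$.

(2) By \eqref{e:mm} and (1), $\ker d\xi_z=N_z$. So the image of $d\xi_z$
equals $d\xi_z(\fh(z))$, which is tangent to the adjoint orbit of
$\xi(z)$. It follows that the characteristic polynomial of $\ad\xi(z)$
has zero differential in $z$, and so is constant on $M$. By (1),
$\xi(z)\in\fh_z$, and therefore $\ad\xi(z)$ is semisimple. Hence the
dimension of its kernel $\fh_z$ is constant.

(3) Choose a Cartan decomposition with $\fh_z\subset\fk$, and a maximal
abelian subalgebra $\ft$ of $\fk$ containing $\xi(z)$. The centralizer of
$\ft$ in $\fh$ lies in $\fh_z\subset\fk$, so it equals $\ft$. Thus
$\ft\subset\fh_z$ is a Cartan subalgebra of $\fh$. As a $\ft$-module,
$\fh(z)\cong\fh/\fh_z$ is a sum of pairwise inequivalent irreducible real
root planes. The complex structure commutes with $\ft$, so it preserves
each of these planes. In particular, $\fk(z)$ is a complex subspace.

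Let $K'$ be the connected subgroup of $G$ with Lie algebra $[\fk,\fk]$.
It is compact. The center of $\fk$ lies in $\ft$, so the orbit $S=K'z$
has tangent space $\fk(z)$ at $z$. Therefore $S$ is a compact connected
complex submanifold. Suppose that $d=\dim_\CC S>0$.

By (2), the spaces $\fh(w)$, $w\in M$, form a holomorphic subbundle $E$
of $TM$, and $TM=E\oplus N$ as smooth complex bundles. The bundle $E$ is
generated by global sections. So $\det E|_S$ has a nonzero holomorphic
section, and $\int_Sc_1(E)\wedge\omega^{d-1}\ge0$. By (1), the fields in
$\fh_z$ vanish on the fiber of $\xi$ through $z$, whose tangent space is
$N_z$. Hence the stabilizer of $z$ in $K'$ acts on $N_z$ through a finite
group. The homogeneous bundle $N|_S$ is then trivial on a finite cover of
$S$, and its real Chern classes vanish. We obtain
$$0\le\int_Sc_1(TM)\wedge\omega^{d-1}=-\frac1{2\pi}\int_S\omega^d<0 .$$
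This contradiction shows that $\fk(z)=0$, that is, $\fh_z=\fk$.
\end{proof}

\begin{Lemma}\label{L:sp}
Suppose that $\fg$ is semisimple and that its Casimir tensor $s$
satisfies $\hat s\equiv0$. Then $M$ splits, $\omega$ is a product metric,
and $\Aut(M)=\Aut(B)\times\Aut(Y)$.
\end{Lemma}

\begin{proof}
We apply Lemma \ref{L:cas} with $\fh=\fg$. The fibers of $\xi$ are
complex submanifolds, since their tangent spaces are the $N_z$. They are
complementary to the orbits. So every $z$ has a neighborhood that $\xi$
maps into the adjoint orbit of $\xi(z)$. As $M$ is connected, $\xi(M)$ is
a single adjoint orbit.

Fix $z_0$ and put $Y=\xi^{-1}(\xi(z_0))$. Let $K_0$ be the connected
subgroup with Lie algebra $\fk=\fg_{z_0}$. Then $\fg_y=\fk$ for all
$y\in Y$, so $K_0$ fixes $Y$ pointwise. An element of $G$ that maps some
point of $Y$ into $Y$ fixes $\xi(z_0)$. It then normalizes $\fk$ and so
belongs to $K_0$. Consequently
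$$G/K_0\times Y\to M,\qquad (gK_0,y)\mapsto gy,$$
is a diffeomorphism. In particular $Y$ is connected. The map is
holomorphic in $y$. For each $y$, the orbit $Gy$ induces an invariant
complex structure on $G/K_0$, which depends continuously on $y$. Such a
structure is determined by a sign on each root plane, so it does not
depend on $y$. Thus $M$ is biholomorphic to $B\times Y$, where $B=G/K_0$.

The manifold $B$ is a symmetric space of noncompact type with an
invariant K\"ahler structure. Hence it is a bounded symmetric domain
\cite[Ch.~VIII]{He}. Clearly $G=\Aut_0(B)$. The group $\Aut(Y)$ is a
closed subgroup of $\Aut(M)$ that meets $G$ trivially, so it is discrete.

The two factors are orthogonal. By $G$-invariance, the $Y$-component of
$\omega$ is pulled back from $Y$. The $B$-component is then closed, and
so it is pulled back from $B$. Finally, the sets $B\times\{y\}$ are the
orbits of $G$, and each set $\{b\}\times Y$ consists of all points with a
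given isotropy group in $G$. Every automorphism normalizes $G$, so it
permutes the sets of each family and is a product map.
\end{proof}

We turn to the growth of the fields in $\fg$. In the next two statements
$M$ may be any complete Riemannian manifold of real dimension $N\ge2$,
and $C,C_1$ denote constants that depend only on $N$. The integral bound
for the Hessian of the distance function in the next proof is the one
used by Colding and Naber \cite{CN}.

\begin{Lemma}\label{L:ja}
Suppose that $\Ric\ge-(N-1)$. Let $\sigma:[0,b]\to M$ be a minimizing
geodesic of unit speed, where $1<b\le4$. Then every Jacobi field $J$
along $\sigma$ satisfies
$$|J(t)|\le C(b-t)^{-C_1}\max_{[1/4,1/2]}|J|,\qquad 1\le t<b .$$
\end{Lemma}

\begin{proof}
We work in a parallel orthonormal frame. For $0<t<b$ let $A(t)$ be the
Hessian of $d(\sigma(0),\cdot)$ at $\sigma(t)$, and let $R(t)$ be the
curvature operator in the Jacobi equation $J''+RJ=0$. Then
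$A'+A^2+R=0$. The function $a=\tr A$ satisfies
$$a'\le N-1-|A|^2\le N-1-\frac{a^2}{N-1},$$
where $|A|$ is the Hilbert--Schmidt norm. Since $a$ is finite on $(0,b)$,
comparison with the corresponding Riccati equation gives
$$-(N-1)\coth(b-t)\le a(t)\le(N-1)\coth t .$$
Integrating the first inequality for $a'$, we obtain
$\int_{1/4}^t|A|^2\le C/(b-t)$. By the Cauchy--Schwarz inequality, the
integral of $|A|$ over each interval
$\{t\ge1/4:2^{-k}\le b-t\le2^{1-k}\}$ is at most $C$. Therefore
\begin{equation}\label{e:log}
\int_{1/4}^t|A|\le C_1\Bigl(1+\log\frac4{b-t}\Bigr),\qquad \frac14\le t<b,
\end{equation}
and we may assume that $C_1\ge1$.

Put $P=J'-AJ$. The Jacobi and Riccati equations give the system
\begin{equation}\label{e:sys}
J'=AJ+P,\qquad P'=-AP,
\end{equation}
in which the curvature no longer appears. Let $\Psi$ solve
$\Psi'=-\Psi A$ with $\Psi(1/4)=I$. Since $A$ is symmetric,
$P=\Psi^TP(1/4)$. Also $(\Psi J)'=\Psi P$, and so
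$$\Psi(1/2)J(1/2)-J(1/4)=\Bigl(\int_{1/4}^{1/2}\Psi\Psi^T\,dt\Bigr)P(1/4).$$
By \eqref{e:log}, $\Psi$ and $\Psi^{-1}$ are bounded by $C$ on
$[1/4,1/2]$. The matrix in parentheses is thus bounded below by $I/C$,
and $|P(1/4)|\le C\max_{[1/4,1/2]}|J|$. The lemma now follows from
\eqref{e:log} and Gronwall's inequality for \eqref{e:sys}.
\end{proof}

\begin{Theorem}\label{T:ha}
Suppose that $-(N-1)\le\Ric\le0$. Then for every Killing field $X$ and
every $x\in M$,
$$\sup_{B(x,2)}|X|\le C\sup_{B(x,1)}|X| .$$
Consequently, $|X(y)|\le e^{C(1+d(x,y))}\sup_{B(x,1)}|X|$ for all
$y\in M$.
\end{Theorem}

\begin{proof}
By Bochner's formula, $\frac12\Delta|X|^2=|\nabla X|^2-\Ric(X,X)\ge0$. If
$M$ is compact, then $|X|$ is constant. So assume that $M$ is not
compact.

Let $Q=\sup_{B(x,1)}|X|$ and $p=1/(2C_1)$. We use polar coordinates
$(t,\theta)$ at $x$, with volume density $\lambda(t,\theta)$. Let
$b(\theta)$ be the minimum of $4$ and the cut distance in the direction
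$\theta$. The restriction of $X$ to a geodesic is a Jacobi field. So for
$1\le t<b(\theta)$ Lemma \ref{L:ja} gives
$$|X(t,\theta)|^p\le CQ^p\,(b(\theta)-t)^{-1/2}.$$
For the same $t$, Bishop's inequality gives
$\lambda(t,\theta)\le C\int_{1/2}^1\lambda(\tau,\theta)\,d\tau$. The
singularity at $t=b(\theta)$ is integrable, and the cut locus is a null
set. Hence
$$\int_{B(x,3)}|X|^p\le CQ^p\Vol B(x,1).$$

Let $y\in B(x,2)$. The mean value inequality of Li and Schoen
\cite[Theorem 2.1]{LS} bounds any power $u^q(y)$, $0<q\le2$, of a
nonnegative subharmonic function $u$ by its mean over $B(y,1)$. The
constant depends only on $q$, the dimension and the lower Ricci bound. We
apply it with $u=|X|^2$ and $q=p/2$. Since $B(y,1)\subset B(x,3)$, and
$\Vol B(x,1)\le\Vol B(y,3)\le C\Vol B(y,1)$ by the Bishop--Gromov
inequality, we get $|X(y)|^p\le CQ^p$. This is the first assertion. The
second follows by applying it repeatedly along a minimizing geodesic.
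\end{proof}

\begin{Lemma}\label{L:va}
Let $M$ and $\Gamma$ be as in Theorem \ref{T:ke}. Let
$s\in\fg_\CC^{\otimes m}$, $m\ge1$, satisfy $\Ad(\gamma)s=\chi(\gamma)s$
for all $\gamma\in\Gamma$, where $\chi(\gamma)\in\CC^*$. Then
$\hat s\equiv0$.
\end{Lemma}

\begin{proof}
Suppose not, and put $u=\log|\hat s|$. The bundle $TM^{\otimes m}$ is
Hermitian--Einstein with constant $-m$. So the Bochner formula gives
$\Delta u\ge m$ off the zeros of $\hat s$. The elements of $\fg$ are
Killing fields. By Theorem \ref{T:ha} there is $L>0$ such that
$$w(z)=\sup_{y\in M}\,\bigl(u(y)-L\,d(z,y)\bigr)$$
is finite. The function $w$ is $L$-Lipschitz and $w\ge u$. By
\eqref{e:inv}, each $\gamma\in\Gamma$ changes $u$ and $w$ by the same
additive constant. Thus $\nabla u$ and the continuous function
$$\psi=e^{\eps(u-w)},\qquad\eps=m/L^2,$$
are $\Gamma$-invariant, and $0\le\psi\le1$.

All integrals below are over $\Gamma\bs M$. Let $\eta\ge0$ be a Lipschitz
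function with compact support in $\Gamma\bs M$, and let
$\psi_\delta=\max(\psi-\delta,0)$ for $\delta>0$. The support of
$\psi_\delta$ misses the zeros of $\hat s$. Where $\psi>\delta$ we have
$\nabla\psi_\delta=\eps\psi(\nabla u-\nabla w)$. Integrating by parts,
\begin{align*}
m\int\eta^2\psi_\delta
&\le-\int\nabla(\eta^2\psi_\delta)\cdot\nabla u\\
&\le\int_{\psi>\delta}\psi\,\Bigl(-\eps\eta^2|\nabla u|^2
 +\bigl(\eps L\eta+2|\nabla\eta|\bigr)\,\eta|\nabla u|\Bigr)\\
&\le\int\psi\,\frac{(\eps L\eta+2|\nabla\eta|)^2}{4\eps}
 \le\frac m2\int\eta^2\psi+\frac{2L^2}m\int|\nabla\eta|^2\psi .
\end{align*}
Letting $\delta\to0$, we obtain
$$\int\eta^2\psi\le\Bigl(\frac{2L}m\Bigr)^2\int|\nabla\eta|^2\psi .$$
Let $r$ be the distance from a point in $\Gamma\bs M$, and let
$\kappa=m/(4L)$. Take $\eta=\max(e^{-\kappa r}-e^{-\kappa T},0)$ and let
$T\to\infty$. Then
$$\int e^{-2\kappa r}\psi\le\frac14\int e^{-2\kappa r}\psi .$$
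This integral is finite because $\psi\le1$ and the volume growth is
subexponential. Hence $\psi\equiv0$, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:ke}.}
If $\fg=0$, we take $Y=M$. Suppose that the radical of $\fg$ is nonzero,
and let $\fa$ be the last nonzero term of its derived series. This is an
abelian ideal invariant under $\Ad(\Gamma)$. The exterior product $s$ of
a basis of $\fa$ satisfies $\Ad(\gamma)s=\det(\Ad(\gamma)|_\fa)\,s$. Then
$\hat s\equiv0$ by Lemma \ref{L:va}, which contradicts Lemma \ref{L:ab}.
So $\fg$ is semisimple. Its Casimir tensor is fixed by $\Ad(\Gamma)$, so
Lemma \ref{L:va} applies to it as well. Lemma \ref{L:sp} completes the
proof.\qed

\section{Proof of Theorem \ref{T:bd}}

In this section $D$ and $\Gamma$ are as in Theorem \ref{T:bd}. The
hypotheses are used only through the next lemma. In cases (a) and (c) its
second part is a familiar Liouville argument (compare \cite{Li} and
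\cite[\S2]{KLW}). In case (b) it rests on the invariance of the von
Neumann dimension \cite{At}, which we verify directly.

\begin{Lemma}\label{L:li}
The group $\Gamma$ is a lattice in $\Aut(D)$, and $\Gamma\cap G$ is a
lattice in $G$. Moreover, for every bounded holomorphic map
$F:D\to\CC^k$ the function $u(z)=\sup_{\gamma\in\Gamma}|F(\gamma z)|^2$
is constant.
\end{Lemma}

\begin{proof}
In cases (a) and (b) the first claim follows from Lemma \ref{L:lat}. In
case (c) we apply that lemma to the Carath\'eodory--Eisenman volume. By
Hironaka's theorem, we may assume that $\Gamma\bs D$ is the complement of
a divisor with normal crossings. The universal cover of each punctured
coordinate polydisc maps holomorphically to $D$. So on such a polydisc
our volume is at most a constant times the Poincar\'e volume, which is
finite near the divisor.

The function $u$ is bounded, invariant, locally Lipschitz and
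plurisubharmonic. In case (c) it extends to a plurisubharmonic function
on the compact manifold, so it is constant. In case (a) it is
subharmonic. Testing against $\eta^2u$, where $\eta$ has compact support
in $\Gamma\bs D$, gives
$\int\eta^2|\nabla u|^2\le4\int u^2|\nabla\eta|^2$. By completeness we
can let $\eta\to1$ with $\sup|\nabla\eta|\to0$. Since the volume is
finite, $u$ is constant.

Consider case (b). For $t\ge0$ let $K_t$ be the Bergman kernel for the
weight $e^{-tu}$, and put
$$\Theta(z,w)=K_t(z,w)\,K(w,z)\,e^{-tu(w)} .$$
The measure $\Theta\,dV(z)\,dV(w)$ is invariant under the diagonal action
of $\Gamma$. As $u$ is bounded, the Cauchy--Schwarz inequality gives
$\int_D|\Theta(z,w)|\,dV(w)\le C_tK(z,z)$. So $\Theta$ is integrable on
$\FF\times D$. Both $\FF\times D$ and $D\times\FF$ are fundamental
domains for the diagonal action. Integrating $\Theta$ over each of them
and using the reproducing properties, we find that
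\begin{equation}\label{e:dim}
\int_\FF K(z,z)\,dV=\int_\FF K_t(z,z)\,e^{-tu(z)}\,dV
\qquad\text{for all }t\ge0 .
\end{equation}

Suppose that $u$ is not constant. Then $du$ exists and is nonzero on a
subset of $\FF$ of positive measure. Let $z$ be a point of this subset.
By Montel's theorem there is a holomorphic map $F_z:D\to\CC^k$ with
$|F_z|^2\le u$ and $|F_z(z)|^2=u(z)$. It is not constant, since otherwise
$u$ would have a minimum at $z$. Put $a=F_z(z)$ and
$f=\exp(t\,F_z\cdot\bar a)$. Then
$$|f|^2e^{-tu}\le e^{t|a|^2}e^{-t|F_z-a|^2},$$
with equality at $z$. By the extremal property of $K_t$,
$$K_t(z,z)\,e^{-tu(z)}\ge\Bigl(\int_De^{-t|F_z-a|^2}\,dV\Bigr)^{-1}
\longrightarrow\infty\qquad\text{as }t\to\infty .$$
By Fatou's lemma this contradicts \eqref{e:dim}.
\end{proof}

\begin{Lemma}\label{L:vb}
Let $s\in\fg_\CC^{\otimes m}$, $m\ge1$, satisfy
$\Ad(\gamma)s=\chi(\gamma)s$ with $|\chi(\gamma)|=1$ for all
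$\gamma\in\Gamma$. Then $\hat s\equiv0$.
\end{Lemma}

\begin{proof}
Fix $z_0\in D$. We smooth the identity map of $D$ in the manner of
G\aa rding. Let $dg$ be a right Haar measure on $G$, let $\theta\ge0$ be
a smooth function on $G$ with compact support and integral $1$, and put
$$f(z)=\int_G\theta(g)\,g(z)\,dg .$$
Then $f:D\to\CC^n$ is holomorphic and bounded. If the support of $\theta$
is close enough to the identity, $df_{z_0}$ is invertible. For $X\in\fg$
we have
$$f(\exp(tX)z)=\int_G\theta(g\exp(-tX))\,g(z)\,dg .$$
Differentiating at $t=0$, we see that $df(X)$ is bounded on $D$. Hence
$h=(df)^{\otimes m}\hat s$ is a bounded holomorphic map from $D$ to
$(\CC^n)^{\otimes m}$.

Suppose that $h\not\equiv0$. Choose $T>0$ so large that the map
$F=(f,Th)$ satisfies $\sup|F|>\sup|f|$. By Lemma \ref{L:li} there are
$\gamma_j\in\Gamma$ with $|F(\gamma_jz_0)|\to\sup|F|$. A subsequence of
$F\circ\gamma_j$ converges uniformly on compact sets, and the norm of the
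limit attains its maximum at $z_0$. So the limit is constant, and
$d(f\circ\gamma_j)_{z_0}\to0$. By \eqref{e:inv},
$$h(\gamma_jz_0)=\chi(\gamma_j)^{-1}
\bigl(d(f\circ\gamma_j)_{z_0}\bigr)^{\otimes m}\hat s(z_0)\longrightarrow0 .$$
Thus $\sup|F|\le\sup|f|$, a contradiction. So $h\equiv0$. It follows that
$\hat s$ vanishes near $z_0$, and hence everywhere.
\end{proof}

\noindent{\it Proof of Theorem \ref{T:bd}.}
Let $\fh$ be the sum of the compact simple ideals of $\fg$. It is
invariant under $\Ad(\Gamma)$, and so is its Casimir tensor. Lemmas
\ref{L:vb} and \ref{L:cas}(3) show that $\fh_z=\fh$ for every $z$. Hence
$\fh=0$.

We now use a theorem of Mostow (\cite[Lemma 3.9]{Mo}; see also
\cite{Ge}): if the Lie algebra of a connected Lie group has no compact
simple ideal, then every lattice in the group meets the nilradical in a
lattice. Suppose that $\fg$ is not semisimple. Then the nilradical $U$ of
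$G$ is nontrivial, and by Lemma \ref{L:li} the group $\Gamma\cap U$ is a
lattice in $U$. Its preimage in the universal cover of $U$ is again a
lattice, and so it meets the center of that cover in a lattice
\cite[Ch.~II]{Ra}. In other words, if $\fa\ne0$ is the center of the Lie
algebra of $U$, then $\{X\in\fa:\exp X\in\Gamma\}$ is a lattice in $\fa$.
Since $\Ad(\Gamma)$ preserves this lattice,
$\det(\Ad(\gamma)|_\fa)=\pm1$ for all $\gamma\in\Gamma$. Lemma \ref{L:vb}
now applies to the exterior product of a basis of $\fa$, and this
contradicts Lemma \ref{L:ab}.

So $\fg$ is semisimple or zero. We apply Lemma \ref{L:vb} to its Casimir
tensor and conclude by Lemma \ref{L:sp}.\qed

\medskip
\noindent{\it Proof of Corollary \ref{C:ka}.}
One of the factors $B$ and $Y$ is a point. If it is $Y$, then $D$ is
symmetric. If it is $B$, then $\Aut(D)$ is discrete, and the lattice
$\Gamma$ has finite index in it.\qed

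\section{Quotients and limits}\label{S:st}

As in the compact case \cite{Fr}, the splitting descends to a finite
cover of the quotient.

\begin{Theorem}\label{T:vp}
Let $M=B\times Y$ and $\Gamma$ be as in Theorem \ref{T:bd}, or as in
Theorem \ref{T:ke} with a quotient of finite volume. Then $\Gamma$ has a
subgroup of finite index of the form $\Gamma_1\times\Gamma_2$, where
$\Gamma_1$ is a lattice in $\Aut_0(B)$ and $\Gamma_2$ has finite index in
$\Aut(Y)$.
\end{Theorem}

\begin{proof}
By Lemmas \ref{L:lat}, \ref{L:sp} and \ref{L:li}, $\Gamma$ is a lattice
in $\Aut(B)\times\Aut(Y)$, and $\Gamma_1=\Gamma\cap G$ is a lattice in
$G=\Aut_0(B)$. The projection of $\Gamma$ to $\Aut(B)$ normalizes
$\Gamma_1$. By the Borel density theorem \cite[Ch.~V]{Ra} the normalizer
of $\Gamma_1$ is discrete, so it contains $\Gamma_1$ with finite index.
The elements of $\Gamma$ that project into $\Gamma_1$ therefore form a
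subgroup of finite index. This subgroup equals $\Gamma_1\times\Gamma_2$
with $\Gamma_2=\Gamma\cap\Aut(Y)$. It is a lattice, so $\Gamma_2$ has
finite index in the discrete group $\Aut(Y)$.
\end{proof}

For example, let $Z$ be a projective manifold and let $E\subset Z$ be a
divisor with simple normal crossings such that $K_Z+E$ is ample. Then
$Z\setminus E$ has a complete K\"ahler--Einstein metric of negative Ricci
curvature and finite volume \cite{Ko}. So a finite unramified cover of
$Z\setminus E$ is the product of a Hermitian locally symmetric manifold
and a manifold whose universal cover has discrete automorphism group.

We now return to the setting of \cite{FMP}. By $D_j\to D$ in $\HH^n$ we
mean that $\partial D_j\to\partial D$ in the Hausdorff metric and that
each compact subset of $D$ lies in $D_j$ for large $j$. No condition is
imposed on the limit in the next theorem.

\begin{Theorem}\label{T:sc}
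Let $D_j\to D$ in $\HH^n$. Suppose that each $D_j$ satisfies the
hypotheses of Theorem \ref{T:bd} for some group $\Gamma_j$, and write
$D_j\cong B_j\times Y_j$. Then for all large $j$ the domain $D$ is the
product of $B_j$ and a complex manifold. In particular, $\Aut_0(D_j)$ is
isomorphic to a closed subgroup of $\Aut_0(D)$.
\end{Theorem}

\begin{proof}
Up to biholomorphism there are finitely many bounded symmetric domains of
dimension at most $n$. So it suffices to show that $B$ is a factor of $D$
when $B_j=B$ for all $j$. Let $H=\Aut_0(B)$, let $\rho_j$ be its action
on $D_j$, and let $\pi_j:D_j\to B$ be the projection. Fix $z_0\in D$ and
$o\in B$. We may assume that $\pi_j(z_0)=o$. After passing to a
subsequence, $\pi_j$ converges to a holomorphic map $\pi:D\to B$.

The orbits of $\rho_j$ are images of uniformly bounded holomorphic maps
of $B$. Hence
$$|\rho_j(g)z-\rho_j(g')z|\le C\,k_B(g\pi_j(z),g'\pi_j(z)),$$
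where $k_B$ is the Kobayashi distance and $C$ does not depend on $j$. By
this bound and Cauchy's estimates, we may assume that $\rho_j(g)z$
converges to a map $\rho(g)z$ uniformly on compact subsets of
$H\times D$.

Let $g$ be close to the identity. Then $\rho(g)z_0\in D$, so
$\rho(g^{-1})\circ\rho(g)$ is the identity near $z_0$. By Hurwitz's
theorem $\rho(g)$ is locally biholomorphic. Each point of $\rho(g)D$ thus
has a fixed neighborhood that lies in $D_j$ for large $j$, and so it
cannot belong to $\partial D$. Therefore $\rho(g)D\subset D$. The same
holds for $g^{-1}$, and $\rho(g)\in\Aut(D)$. Since $H$ is connected,
$\rho$ is a continuous action of $H$ on $D$, and $\pi$ is equivariant.

In particular $\pi$ is a submersion, and $Y=\pi^{-1}(o)$ is a complex
manifold. Each $y\in Y$ is a limit of points $y_j\in\pi_j^{-1}(o)$. So
the stabilizer of $o$ in $H$ fixes $y$. The map $go\mapsto\rho(g)y$ is
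holomorphic on $B$, being the limit of the maps
$go\mapsto\rho_j(g)y_j$. Thus $(go,y)\mapsto\rho(g)y$ is a separately
holomorphic bijection of $B\times Y$ onto $D$, and so it is a
biholomorphism.
\end{proof}

Finally, the hypotheses of Theorem \ref{T:bd} cannot be replaced by the
finiteness of an arbitrary invariant volume.

\begin{Example}
There is a bounded domain $D\subset\CC^2$ of finite
Carath\'eodory--Eisenman volume such that $\Aut(D)$ is compact and has
positive dimension. In particular, $D$ does not split.
\end{Example}

\noindent{\it Construction.} Let $D$ consist of the points $z$ of the
unit ball such that either $|z_2|<\eps(|z_1|)$, or
$\bigl||z|-1+2^{-j}\bigr|<\eps_j$ for some $j\ge1$. Choose the positive
continuous function $\eps$ and the positive numbers $\eps_j$ so small
that $D$ has finite measure for the invariant volume of the ball.

The set $D$ is a Reinhardt domain containing $0$, and it contains spheres
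of radii tending to $1$. So bounded holomorphic functions on $D$ extend
to the ball with the same bound. Hence the Carath\'eodory--Eisenman
volume of $D$ is the restriction of that of the ball, and it is finite.
For the same reason automorphisms of $D$ extend to the ball. They form a
closed group that preserves an open set of finite invariant volume, so
this group is compact. It contains the torus of rotations of the two
coordinates.\qed

\begin{thebibliography}{KLW}
\bibitem[At]{At} M. F. Atiyah, {\em Elliptic operators, discrete groups
and von Neumann algebras}, Ast\'erisque {\bf 32--33} (1976), 43--72.
\bibitem[BD]{BD} E. Bedford, J. Dadok, {\em Bounded domains with
prescribed group of automorphisms}, Comment. Math. Helv. {\bf 62} (1987),
561--572.
\bibitem[CY]{CY} S.-Y. Cheng, S.-T. Yau, {\em On the existence of a
complete K\"ahler metric on noncompact complex manifolds and the
regularity of Fefferman's equation}, Comm. Pure Appl. Math. {\bf 33}
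(1980), 507--544.
\bibitem[CN]{CN} T. H. Colding, A. Naber, {\em Sharp H\"older continuity
of tangent cones for spaces with a lower Ricci curvature bound and
applications}, Ann. of Math. {\bf 176} (2012), 1173--1229.
\bibitem[Fr]{Fr} S. Frankel, {\em Locally symmetric and rigid factors for
complex manifolds via harmonic maps}, Ann. of Math. {\bf 141} (1995),
285--300.
\bibitem[FM]{FM} B. L. Fridman, D. Ma, {\em Perturbation of domains and
automorphism groups}, arXiv:math/0212005.
\bibitem[FMP]{FMP} B. L. Fridman, D. Ma, E. A. Poletsky, {\em Upper
semicontinuity of the dimensions of automorphism groups of domains in
$\CC^n$}, Amer. J. Math. {\bf 125} (2003), 289--299; arXiv:math/0210292.
\bibitem[Ge]{Ge} A. Geng, {\em When are radicals of Lie groups
lattice-hereditary?}, New York J. Math. {\bf 21} (2015), 321--331.
\bibitem[He]{He} S. Helgason, {\em Differential Geometry, Lie Groups, and
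Symmetric Spaces}, Academic Press, 1978.
\bibitem[Ko]{Ko} R. Kobayashi, {\em K\"ahler--Einstein metric on an open
algebraic manifold}, Osaka J. Math. {\bf 21} (1984), 399--418.
\bibitem[KLW]{KLW} L. Kuai, K. Liu, Y. Wu, {\em Rigidity of complex
bounded domains with finite-volume quotients}, arXiv:1801.00459, revised
version.
\bibitem[LS]{LS} P. Li, R. Schoen, {\em $L^p$ and mean value properties
of subharmonic functions on Riemannian manifolds}, Acta Math. {\bf 153}
(1984), 279--301.
\bibitem[Li]{Li} V. Ya. Lin, {\em Liouville coverings of complex spaces,
and amenable groups}, Math. USSR-Sb. {\bf 60} (1988), 197--216.
\bibitem[MY]{MY} N. Mok, S.-T. Yau, {\em Completeness of the
K\"ahler--Einstein metric on bounded domains and the characterization of
domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math.
{\bf 39}, Part 1 (1983), 41--59.
\bibitem[Mo]{Mo} G. D. Mostow, {\em Arithmetic subgroups of groups with
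radical}, Ann. of Math. {\bf 93} (1971), 409--438.
\bibitem[Na]{Na} A. M. Nadel, {\em Semisimplicity of the group of
biholomorphisms of the universal covering of a compact complex manifold
with ample canonical bundle}, Ann. of Math. {\bf 132} (1990), 193--211.
\bibitem[Ra]{Ra} M. S. Raghunathan, {\em Discrete Subgroups of Lie
Groups}, Springer-Verlag, 1972.
\bibitem[SZ]{SZ} R. Saerens, W. R. Zame, {\em The isometry groups of
manifolds and the automorphism groups of domains}, Trans. Amer. Math.
Soc. {\bf 301} (1987), 413--429.
\bibitem[ST]{ST} G. Shabat, A. Tumanov, {\em Realizing semisimple Lie
groups as holomorphic automorphism groups of bounded domains},
arXiv:2504.03134.
\bibitem[Si]{Si} Y.-T. Siu, {\em Uniformization in several complex
variables}, in: Contemporary Geometry, Plenum, 1991, 95--130.
\end{thebibliography}
\end{document}
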